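\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\flow}{\mathcal{P}}
\newcommand{\wflow}{\widehat{\mathcal{P}}}
\newcommand{\lists}{\mathcal{L}}
\newcommand{\tracks}{\mathcal{Q}}

\title{Directed flow-augmentation with success probability $2^{-\Oh(k\log k)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a new flow-augmentation algorithm for directed graphs. Its input is a graph $G$ with $n$ vertices and $m$ arcs, terminals $s,t$, and an integer $k$. In time $k^{\Oh(1)}(n+m)$ it adds random arcs to $G$ so that any fixed minimal $st$-cut with at most $k$ arcs turns into a minimum $st$-cut with probability $2^{-\Oh(k\log k)}$. The previous bound, due to Kim, Kratsch, Pilipczuk, and Wahlstr\"om, was $2^{-\Oh(k^4\log k)}$. If the size of the cut exceeds the maximum flow by $r\ge1$, the probability is at least $k^{-\Oh(r)}$, which is optimal for $r\le k^{1-\varepsilon}$. A deterministic version covers all minimal cuts of size at most $k$ with $2^{\Oh(k\log k)}$ augmentations, a number independent of $n$.

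As consequences, we solve
\begin{enumerate}
\item \textsc{Weighted $st$-Cut} in time $2^{\Oh(k\log k)}(n+m)^{\Oh(1)}$ and weighted \textsc{$\ell$-Chain SAT} in time $2^{\Oh(k\ell\log(k\ell))}(n+m)^{\Oh(1)}$;
\item \textsc{Weighted Directed Feedback Vertex Set} in time $2^{\Oh(k\log^2k)}(n+m)^{\Oh(1)}$, where the previous exponent was $\Oh(k^8\log k)$.
\end{enumerate}
\end{abstract}

\section{Introduction}

In many graph separation problems the solution is an inclusion-wise minimal cut between two terminals, but weights or side constraints prevent it from having minimum cardinality. Minimum cuts are much easier to handle, since they form a lattice that is described by a single maximum flow.

The \emph{flow-augmentation} technique of Kim, Kratsch, Pilipczuk, and Wahlstr\"om~\cite{I} reduces the first situation to the second. Their algorithm adds undeletable arcs to a directed graph so that an unknown minimal cut of size at most $k$ becomes minimum with probability $2^{-\Oh(k^4\log k)}$. This established the fixed-parameter tractability of \textsc{Chain SAT} and of several weighted cut problems~\cite{I,weighted}, and led to a dichotomy for Boolean \textsc{MinCSP}~\cite{III}.

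Every application pays the inverse of the success probability. For undirected graphs the same authors achieved probability $2^{-\Oh(k\log k)}$ and linear running time~\cite{II}. For directed graphs the exponent $\Oh(k^4\log k)$ has remained the best known; see the recent papers~\cite{ASW,exact}.

In this work we obtain the undirected bounds in directed graphs. Moreover, the exponent depends only on how far the cut is from being minimum. Throughout, $|G|=n+m$ is the number of vertices plus the number of arcs, $\lambda$ is the value of a maximum $st$-flow in $G$, and $k\ge2$.

\begin{theorem}\label{thm:main}
Given a directed graph $G$, distinct vertices $s,t$, and an integer $k$, one can sample in time $k^{\Oh(1)}|G|$ a set $A\subseteq V(G)\times V(G)$ with the following property. Each minimal $st$-cut $Z$ of $G$ with $|Z|\le k$ is a minimum $st$-cut of $G+A$ with probability at least
\[ \tfrac18\,(32k^3)^{-4(|Z|-\lambda)}\ \ge\ 2^{-\Oh(k\log k)}. \]
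\end{theorem}

Here $G+A$ arises from $G$ by inserting the pairs of $A$ as arcs of infinite capacity. The proof is in Section~\ref{sec:main}. It covers the more general formulation of~\cite{I}, with star cuts and witnessing flows, which is the one used in~\cite{III}.

The deterministic algorithm of~\cite{I} outputs $2^{\Oh(k^4\log k)}(\log n)^{\Oh(k^3)}$ sets of arcs. Besides lowering the exponent, we remove the dependence on $n$.

\begin{theorem}\label{thm:main-det}
Given $G,s,t,k$ as above with $\lambda\le k$, one can compute in time $2^{\Oh(k\log k)}|G|^{\Oh(1)}$ a family $\mathcal A$ of at most $k^{\Oh(k-\lambda)}\le 2^{\Oh(k\log k)}$ subsets of $V(G)\times V(G)$ such that each minimal $st$-cut of $G$ with at most $k$ arcs is a minimum $st$-cut of $G+A$ for some $A\in\mathcal A$.
\end{theorem}

A simple example (Proposition~\ref{prop:lb}) shows that for $r=k-\lambda$ the family may need $\binom{k-1}{r}$ members, and that no success probability above $\binom{k-1}{r}^{-1}$ can be guaranteed. Hence, for fixed $\varepsilon>0$ and $1\le r\le k^{1-\varepsilon}$, both theorems are optimal up to the constant in the exponent. In terms of $k$ alone the example gives only $2^{\Omega(k)}$, and we leave open whether probability $2^{-\Oh(k)}$ is attainable.

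\paragraph{Applications}
\textsc{Weighted $st$-Cut} asks for an $st$-cut with at most $k$ arcs and total weight at most $W$, where weights are positive integers. A lightest cut among those of minimum cardinality is found by one maximum flow computation, after adding a large constant to all weights. As in~\cite{I}, combining this with flow-augmentation gives an algorithm.

\begin{corollary}
\textsc{Weighted $st$-Cut} in directed graphs can be solved in randomized time $k^{\Oh(k-\lambda)}|G|^{\Oh(1)}$ and in deterministic time $2^{\Oh(k\log k)}|G|^{\Oh(1)}$.
\end{corollary}

In \textsc{Weighted Bundled Cut}, arcs are grouped into bundles and one pays for the bundles that the cut touches; see Section~\ref{ss:bundled} for the definitions. The tractable case identified in~\cite{I} was solved there with exponent $\Oh(k^4d^4\log(kd))$.

\begin{theorem}\label{thm:bundled}
Instances of \textsc{Weighted Bundled Cut} with pairwise linked deletable edges and at most $d$ deletable edges per bundle can be solved in time $2^{\Oh(kd\log(kd))}|G|^{\Oh(1)}$.
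\end{theorem}

With $d=\ell$ this includes weighted \textsc{$\ell$-Chain SAT}, where every bundle is a path with at most $\ell$ arcs.

\textsc{Weighted Directed Feedback Vertex Set} asks for at most $k$ vertices of total weight at most $W$ that hit all directed cycles. It was solved in~\cite{I} in time $2^{\Oh(k^8\log k)}|G|^{\Oh(1)}$ by a reduction to bundled cuts with $d=\Oh(k)$. That reduction now gives exponent $\Oh(k^2\log k)$. Using the dependence on $|Z|-\lambda$ we do better, and come within a factor $\log k$ in the exponent of the algorithm of Chen et al.~\cite{CLLOR} for the unweighted problem.

\begin{theorem}\label{thm:dfvs}
\textsc{Weighted Directed Feedback Vertex Set} and \textsc{Weighted Directed Feedback Arc Set} can be solved in deterministic time $2^{\Oh(k\log^2k)}|G|^{\Oh(1)}$.
\end{theorem}

\paragraph{Earlier and related work}
The closest earlier work is~\cite{I}. We take from it the problem, the notions of star cut and witnessing flow, and the idea of measuring how far residual reachability extends along the flow paths. The description of minimum cuts by closed sets of the residual network goes back to Picard and Queyranne~\cite{PQ}. The algorithms of~\cite{I,II} divide the graph along a sequence of minimum cuts and recurse into the pieces. Ours is not recursive. It maintains $\Oh(k)$ lists of vertices, which stay useful when the flow changes.

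Our sampling step is an instance of random separation~\cite{CCC}. To remove the dependence on $n$ we use important cuts~\cite{Marx,CLLOR}, in the manner of Marx's anti-isolation lemma (see~\cite{PW}). The proof of Theorem~\ref{thm:bundled} is that of~\cite{I} with a cheaper guessing step.

Flow-augmentation has recently been applied to exact-weight cut problems~\cite{exact} and to fault-tolerant oracles. For the latter, Anand, Saranurak, and Wang~\cite{ASW} derived a rooted variant, and they note that it inherits any improvement of the exponent of~\cite{I}.

\section{Preliminaries}

\subsection{Cuts, flows}

We use the terminology of~\cite{I}. Graphs are directed and may have parallel arcs. Each arc has capacity $1$ (a \emph{unit} arc) or $+\infty$. Paths are simple, and loops are ignored. The sets of arcs leaving and entering a vertex set $X$ are $\delta^+(X)$ and $\delta^-(X)$. In weighted problems, $|G|$ also counts the bits of the weights.

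An \emph{$st$-flow} $\flow$ is a multiset of $st$-paths that uses each unit arc at most once; its value is $|\flow|$. An \emph{$st$-cut} is a set $Z$ of unit arcs that meets all $st$-paths. Its \emph{$s$-side} is the set $S$ of vertices that $s$ reaches in $G-Z$, and its \emph{excess} is $|Z|-\lambda$. We call $Z$ a \emph{star $st$-cut} if $Z=\delta^+(S)$. All minimal cuts are star cuts. The \emph{core} of a star cut $Z$ consists of those of its arcs whose head reaches $t$ in $G-Z$.

A set $A\subseteq V(G)\times V(G)$ is \emph{compatible} with a star cut $Z$ if no arc of $A$ leaves the $s$-side $S$ of $Z$. In that case $Z$ is a star cut of $G+A$ with the same $s$-side, and it is minimal in $G+A$ if it is minimal in $G$. Let $\wflow$ be a maximum $st$-flow in $G+A$. The pair $(A,\wflow)$ is \emph{compatible} with $Z$ if
\begin{itemize}
\item $A$ is compatible with $Z$,
\item the core of $Z$ in $G+A$ is a minimum $st$-cut of $G+A$, and
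\item $\wflow$ is a \emph{witnessing flow}, that is, it uses no arc of $Z$ outside this core.
\end{itemize}
For minimal $Z$ the core is $Z$ itself.

\begin{lemma}\label{lem:cert}
Let $A$ be compatible with a star cut $Z$, and let $\wflow$ be an $st$-flow in $G+A$ each of whose paths contains exactly one arc of $Z$. If these arcs form an $st$-cut $C$ of $G+A$, then $(A,\wflow)$ is compatible with $Z$.
\end{lemma}
\begin{proof}
Since $|C|=|\wflow|$, the cut is minimum and the flow is maximum. The flow paths show that $C$ is contained in the core. Conversely, an arc $z$ of the core lies on an $st$-path that has no other arc of $Z$. This path meets $C\subseteq Z$, so $z\in C$.
\end{proof}

The \emph{residual network} $G^\flow$ consists of all arcs of $G$ other than the unit arcs used by $\flow$, together with a reversed copy of each arc of each path of $\flow$. A vertex set is \emph{closed} if no arc of $G^\flow$ leaves it.

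\begin{lemma}\label{lem:res}
Let $\flow$ be an $st$-flow in $G$.
\begin{enumerate}[(i)]
\item A closed set $X$ meets each path of $\flow$ in a prefix. If $s\in X$ and $t\notin X$, then $\delta_G^+(X)$ is an $st$-cut of size $|\flow|$ with one arc on each path of $\flow$.
\item If $s\in S$, $t\notin S$, and $Z=\delta_G^+(S)$ consists of unit arcs, then exactly $|Z|-|\flow|$ arcs of $G^\flow$ leave $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The prefix property in (i) is forced by the reversed arcs. Thus, if $s\in X$ and $t\notin X$, each path leaves $X$ exactly once. An arc of $\delta^+_G(X)$ is missing from $G^\flow$, so it is a unit arc used by $\flow$.

For (ii), a path with $q$ arcs in $Z$ enters $S$ exactly $q-1$ times. In the residual network it removes $q$ arcs leaving $S$ and creates $q-1$.
\end{proof}

\subsection{Color-coding and important cuts}

We say that a set $J$ \emph{isolates $i$ from $D$} if $i\in J$ and $J\cap D=\emptyset$. We derandomize the choice of such sets by the usual hashing modulo primes~\cite{FKS}.

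\begin{lemma}\label{lem:primes}
For integers $M,d\ge2$ one can compute, in time polynomial in $M$ and $d$, a family of $(d\log M)^{\Oh(1)}$ subsets of $[M]$ such that for all $i\in[M]$ and $D\subseteq[M]\setminus\{i\}$ with $|D|\le d$, some member isolates $i$ from $D$.
\end{lemma}
\begin{proof}
Take all residue classes modulo each of the first $\lfloor d\log_2M\rfloor+1$ primes. One of these primes does not divide $\prod_{j\in D}|i-j|\le M^d$. The class of $i$ modulo this prime avoids $D$.
\end{proof}

The next statement follows from the perfect hash families of~\cite{NSS}. We need it only in Section~\ref{sec:app}.

\begin{theorem}\label{thm:cc}
Given finite sets $U,B$ and an integer $q$, one can compute in time $(2|B|)^{\Oh(q)}|U|^{\Oh(1)}$ a family of functions $U\to B$ that contains an extension of every partial function defined on at most $q$ elements.
\end{theorem}

Finally, we state the enumeration theorem for directed important cuts, applied to the reversed graph; see~\cite[Chapter~8]{book}.

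\begin{theorem}\label{thm:imp}
Let $x,y$ be distinct vertices of a graph $H$ and let $q\ge0$. Call $U\subseteq V(H)$ \emph{admissible} if $y\in U$, $x\notin U$, every vertex of $U$ reaches $y$ in $H[U]$, and $\delta^-(U)$ has total capacity at most $q$. In time $2^{\Oh(q)}|H|^{\Oh(1)}$ one can list at most $4^q$ admissible sets such that every admissible set is contained in a listed one.
\end{theorem}

\section{Directed Flow-Augmentation}\label{sec:main}

An \emph{instance} is a tuple $(G,s,t,k)$ with $s\ne t$, $k\ge2$, and $\lambda\le k$. (If $\lambda>k$, which $k+1$ augmenting path searches detect, there is no cut to consider.) The following two results imply Theorems~\ref{thm:main} and~\ref{thm:main-det}. In both, a \emph{pair} means a set $A\subseteq V(G)\times V(G)$ together with a maximum $st$-flow $\wflow$ in $G+A$.

\begin{theorem}\label{thm:star}
Given an instance, one can sample in time $k^{\Oh(1)}|G|$ a pair $(A,\wflow)$ such that, for each star $st$-cut $Z$ of size at most $k$ and excess $r$, the pair is compatible with $Z$ with probability at least $\frac18(32k^3)^{-4r}$.
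\end{theorem}

\begin{theorem}\label{thm:star-det}
Given an instance and an integer $0\le r\le k$, one can compute deterministically
\begin{enumerate}[(a)]
\item in time $(k\log n)^{\Oh(r)}(k|G|)^{\Oh(1)}$, a family of $(k\log n)^{\Oh(r)}$ pairs that contains a compatible pair for each star $st$-cut of size at most $k$ and excess at most $r$;
\item in time $2^{\Oh(k)}k^{\Oh(r)}|G|^{\Oh(1)}$, a family of $k^{\Oh(r)}$ pairs that contains a compatible pair for each minimal $st$-cut of size at most $k$ and excess at most $r$.
\end{enumerate}
\end{theorem}

Since $(\ln n)^q\le q!\,n$ for every $q$, both running times are at most $2^{\Oh(k\log k)}|G|^{\Oh(1)}$. If $\lambda=0$, then $(\emptyset,\emptyset)$ is compatible with every star cut by Lemma~\ref{lem:cert}. We therefore assume $\lambda\ge1$.

For the analysis, fix a star cut $Z$ with $|Z|\le k$ and excess at most $r$. Let $S$ be its $s$-side and let $T=V(G)\setminus S$.

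The plan is as follows. The algorithm cannot find an arc of $Z$. It can, however, build a list of vertices that stays inside $S$ until it has passed the tail of such an arc, and a similar list inside $T$ for the head. A maximum flow provides these lists for $\lambda$ tails and $\lambda$ heads. We show that, until we are done, a guess that succeeds with probability $k^{-\Oh(1)}$ either increases the flow or yields a list for one more tail or head. Each of these three events can happen at most $r$ times.

\subsection{Lists, layers, and segments}

An \emph{$s$-list} is a sequence of distinct vertices starting with $s$. Its \emph{good prefix} is its longest prefix contained in $S$. A \emph{$t$-list} starts with $t$, and its good prefix is its longest prefix contained in $T$. Good prefixes are not known to the algorithm.

A \emph{state} consists of a set $A\subseteq V(G)\times V(G)$, a maximum $st$-flow $\flow$ in $G+A$, a collection $\lists_s$ of $s$-lists, and a collection $\lists_t$ of $t$-lists. It is \emph{sound} if $A$ is compatible with $Z$; then $|\flow|\le|Z|\le k$. A vertex is \emph{captured} if it lies in the good prefix of a list of the state.

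In the \emph{initial state}, $A=\emptyset$ and $\flow$ is any maximum flow $\flow_0$ of $G$. The collection $\lists_s$ holds the vertex sequences of the paths of $\flow_0$, and $\lists_t$ holds their reversals. Lists are never changed or removed.

In the lemmas of Sections~3.1--3.4 the state is sound. The operators $\delta^\pm$ refer to $G+A$, and ``residual'' and ``closed'' refer to $(G+A)^\flow$.

Let $L=(u_1,\dots,u_p)$ be an $s$-list. For $a\in[p]$, let $R_a$ be the set of vertices residually reachable from $\{u_1,\dots,u_a\}$, and put $R_0=\emptyset$ and $R_{p+1}=V(G)$. These sets are closed and nested. The differences $R_a\setminus R_{a-1}$, $a\in[p+1]$, are the \emph{layers} of $L$.

By Lemma~\ref{lem:res}(i), the nonempty intersections of the layers with a path $P\in\flow$ partition $V(P)$ into consecutive intervals $I_1,\dots,I_h$, numbered from $s$ to $t$. We call them the \emph{$L$-segments} of $P$. A segment is \emph{dirty} if it is not contained in $S$. For $i\in[h]$ we write
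\[ D(i)=\{j<i \mid I_j\text{ is dirty}\}. \]
Let $X_L=R_{a^*}$, where $a^*\ge1$ is the length of the good prefix of $L$. Each segment is contained in $X_L$ or disjoint from it.

\begin{lemma}\label{lem:dirty}
For each $P\in\flow$, at most $k$ of the $L$-segments of $P$ contained in $X_L$ are dirty.
\end{lemma}
\begin{proof}
Suppose that $a\le a^*$ and that the layer $R_a\setminus R_{a-1}$ contains a vertex $v\in T$. There is a residual path from $u_a$ to $v$. It stays in the layer, because $R_a$ and $R_{a-1}$ are closed. As $u_a\in S$, the layer contains both ends of a residual arc leaving $S$. The layers are disjoint, and there are at most $k$ such arcs by Lemma~\ref{lem:res}(ii).
\end{proof}

Let $X=\bigcup_{L\in\lists_s}X_L$ be the set of vertices residually reachable from a captured vertex of $S$. Let $Y$ be the set of vertices that residually reach a captured vertex of $T$. Then $s\in X$ and $t\in Y$, and both $X$ and $V(G)\setminus Y$ are closed.

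\subsection{The operations}

\paragraph{Bridging}
This operation takes an $s$-list $L=(u_1,\dots,u_p)$ and a $t$-list $L'$. For $a\in[p]$, let $w_a$ be the first vertex of $L'$ that belongs to $R_a$, or $w_a=s$ if there is none. Put $u_{p+1}=t$. The operation adds the arcs $(w_a,u_{a+1})$, $a\in[p]$, to $A$ and recomputes the maximum flow.

\begin{lemma}\label{lem:bridge}
If $X\cap Y\neq\emptyset$, then there are $L\in\lists_s$ and $L'\in\lists_t$ for which bridging keeps the state sound and increases $|\flow|$.
\end{lemma}
\begin{proof}
Choose $L$ and $L'$ so that $X_L=R_{a^*}$ meets the good prefix of $L'$. For $a<a^*$ we have $u_{a+1}\in S$. For $a\ge a^*$ the set $R_a$ meets the good prefix of $L'$, so $w_a$ belongs to that prefix and hence to $T$. Thus no new arc leaves $S$.

Consider the residual network of the old flow with the new arcs added. If $s$ reaches $u_1,\dots,u_a$ in it, then $s$ reaches $w_a\in R_a$ and therefore $u_{a+1}$. As $u_1=s$, induction gives an augmenting path to $u_{p+1}=t$.
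\end{proof}

\paragraph{Extension}
An \emph{$s$-extension} takes an $s$-list $L$, a path $P\in\flow$ with $L$-segments $I_1,\dots,I_h$, and a set $J\subseteq[h]$. It adds to $\lists_s$ the list of the vertices of $\{s\}\cup\bigcup_{j\in J}I_j$, in their order on $P$. It changes neither $A$ nor $\flow$.

\begin{lemma}\label{lem:extend}
Suppose that $t\notin X$ and that some arc of $\delta^+(X)$ has its head in $S$. Then there are $L\in\lists_s$, $P\in\flow$, and an index $i$ with $|D(i)|\le k$ such that, for every $J$ isolating $i$ from $D(i)$, the $s$-extension with $(L,P,J)$ captures the tail of an arc of $Z$ whose tail was not captured before.
\end{lemma}
\begin{proof}
Let $(x,y)\in\delta^+(X)$ with $y\in S$. By Lemma~\ref{lem:res}(i), this arc lies on a path $P\in\flow$, and $X\cap V(P)$ is the prefix ending at $x$. Choose $L$ with $x\in X_L$. Then $X_L\cap V(P)$ is the same prefix.

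Follow $P$ from $y$ until it first uses an arc leaving $S$. This arc belongs to $Z$; let $w$ be its tail. The subpath $P[y,w]$ lies in $S$. Since $w\notin X$, the vertex $w$ is not captured.

Let $I_i$ be the $L$-segment containing $w$. Every earlier segment is contained in $X_L$ or in $P[y,w]$, and those of the second kind are not dirty. Lemma~\ref{lem:dirty} gives $|D(i)|\le k$.

Now let $J$ isolate $i$ from $D(i)$. The new list contains $w$. A vertex preceding $w$ in the list is $s$, or lies in a segment that is not dirty, or lies in $I_i$ and hence on $P[y,w]$. All these vertices are in $S$, so $w$ is captured.
\end{proof}

A \emph{$t$-extension} is the mirror image of an $s$-extension: we reverse all arcs and exchange $s$ with $t$, $S$ with $T$, and $\lists_s$ with $\lists_t$. This exchanges $X$ with $Y$. The proofs of Lemmas~\ref{lem:dirty} and~\ref{lem:extend} use only that $Z=\delta^+(S)=\delta^-(T)$ consists of at most $k$ unit arcs, so they remain valid after mirroring. Thus, if $s\notin Y$ and some arc of $\delta^-(Y)$ has its tail in $T$, a suitable $t$-extension captures a new head of an arc of $Z$.

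\subsection{The measure of progress}

An operation is \emph{correct} if its arguments are as provided by Lemma~\ref{lem:bridge}, by Lemma~\ref{lem:extend}, or by the mirror image of Lemma~\ref{lem:extend}. A sound state is \emph{terminal} if
\[ S\subseteq X,\qquad t\notin X,\qquad \delta^+(X)\subseteq Z. \]
The next lemma uses the fact that $s$ reaches every vertex of $S$ inside $S$.

\begin{lemma}\label{lem:dichotomy}
In a sound state that is not terminal, the hypothesis of Lemma~\ref{lem:bridge}, of Lemma~\ref{lem:extend}, or of the mirror image of Lemma~\ref{lem:extend} holds.
\end{lemma}
\begin{proof}
Assume that none holds. Then $X\cap Y=\emptyset$, so $t\notin X$ and $s\notin Y$. Consequently, all arcs of $\delta^+(X)$ have their heads in $T$, and all arcs of $\delta^-(Y)$ have their tails in $S$.

A path from $s$ inside $S$ cannot use an arc of $\delta^+(X)$. Hence $S\subseteq X$. An arc of $\delta^-(Y)$ has its tail in $S\subseteq X$ and its head outside $X$, so it belongs both to $Z$ and to $\delta^+(X)$. By Lemma~\ref{lem:res}(i), applied to $X$ and to $V(G)\setminus Y$, we have $|\delta^+(X)|=|\flow|=|\delta^-(Y)|$. Therefore $\delta^+(X)=\delta^-(Y)\subseteq Z$, and the state is terminal.
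\end{proof}

\begin{lemma}\label{lem:progress}
A sequence of correct operations starting from the initial state has length at most $3r$. All its states are sound and satisfy $|\flow|,|\lists_s|,|\lists_t|\le k$.
\end{lemma}
\begin{proof}
Correct operations preserve soundness. Consider three nonnegative integers: $|Z|-|\flow|$, the number of arcs of $Z$ with uncaptured tail, and the number of arcs of $Z$ with uncaptured head.

On each path of $\flow_0$, the tail of the first arc of $Z$ and the head of the last arc of $Z$ are captured in the initial state. The paths share no arc of $Z$, so each of the three integers is initially at most $|Z|-\lambda\le r$. None of them ever increases. A correct bridging, $s$-extension, or $t$-extension decreases the first, second, or third, respectively. Hence there are at most $|Z|-\lambda$ operations of each type, and each collection has at most $\lambda+(|Z|-\lambda)\le k$ lists.
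\end{proof}

If $Z$ is minimal, then in a terminal state the cut $\delta^+(X)\subseteq Z$ equals $Z$. By Lemmas~\ref{lem:res}(i) and~\ref{lem:cert}, the pair $(A,\flow)$ is then compatible with $Z$. General star cuts need one more step.

\subsection{The witnessing flow}

In a terminal state, call a path of $\flow$ \emph{faulty} if it contains more than one arc of $Z$. There are at most $|Z|-|\flow|\le r$ faulty paths.

Let $P\in\flow$ have $L$-segments $I_1,\dots,I_h$ for an $s$-list $L$. For $j<h$, let $e_j$ be the arc of $P$ from $I_j$ to $I_{j+1}$. To \emph{shortcut $P$ with $(L,J)$}, where $J\subseteq[h]$, we keep the arcs $e_j$ with $j\in J\setminus\{h\}$ and replace each maximal run of other arcs of $P$ by a single arc with the same ends. The new arcs are added to $A$. When several paths are shortcut, all segments are computed before any change is made.

\begin{lemma}\label{lem:shortcut}
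In a terminal state, one can assign to each faulty path $P$ a list $L_P\in\lists_s$, an index $i_P$, and a set $D_P\not\ni i_P$ of at most $2k$ indices so that the following holds. If every faulty path $P$ is shortcut with $(L_P,J_P)$, where $J_P$ isolates $i_P$ from $D_P$, then the resulting pair is compatible with $Z$.
\end{lemma}
\begin{proof}
The cut $C=\delta^+(X)\subseteq Z$ has one arc $c_P$ on each path $P\in\flow$. For faulty $P$, choose $L_P$ so that $X_{L_P}$ contains the tail of $c_P$. Then $X_{L_P}\cap V(P)=X\cap V(P)=I_1\cup\dots\cup I_i$ for some $i=i_P$, and $c_P=e_i$. Let $D_P$ be the set of $j<i$ for which $I_j$ or $I_{j+1}$ is dirty. By Lemma~\ref{lem:dirty}, $|D_P|\le2k$.

The shortcut path still contains $c_P$. Its vertices up to the tail of $c_P$ are $s$, this tail, and ends of arcs $e_j$ with $j<i$ and $j\notin D_P$. All of them lie in $S$. Its remaining vertices lie outside $X\supseteq S$. Thus $c_P$ is its only arc in $Z$, and each new arc has both ends in $S$ or both ends outside $X$. No new arc leaves $S$ or $X$, so $A$ remains compatible with $Z$ and $C$ remains an $st$-cut. Lemma~\ref{lem:cert} applies.
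\end{proof}

\subsection{Probability analysis}

We now prove Theorem~\ref{thm:star}. The algorithm starts from the initial state and runs for at most $3k+1$ rounds. In each round it picks uniformly one of four actions: bridging, $s$-extension, $t$-extension, or \emph{finishing}. To finish, it marks each path of $\flow$ independently with probability $1/(2k)$, shortcuts the marked paths, and returns the resulting pair.

Whenever a list or a path is needed, it is picked uniformly from the relevant collection. Whenever a set $J\subseteq[h]$ is needed, each index is included independently with probability $1/(4k)$. The algorithm gives up and returns $(\emptyset,\flow_0)$ if the flow value exceeds $k$, if it runs out of rounds, or if the flow after shortcutting is not maximum.

Each bridging and each shortcut adds at most $n$ arcs, so the graph always has $\Oh(m+kn)$ arcs. The layers of a list are found by one graph search, resumed from $u_1,u_2,\dots$ in turn. A flow computation needs at most $k+1$ augmenting paths. The running time is therefore $k^{\Oh(1)}|G|$.

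If $i\notin D$ and $|D|\le2k$, the random set $J$ isolates $i$ from $D$ with probability at least
\[ \frac1{4k}\Bigl(1-\frac1{4k}\Bigr)^{2k}\ge\frac1{8k}. \]
Condition on any history of correct operations. If the state is not terminal, Lemmas~\ref{lem:dichotomy} and~\ref{lem:progress} show that the next action is a correct operation with probability at least $\frac14\cdot\frac1{k^2}\cdot\frac1{8k}$. Hence correct operations lead to a terminal state within $3r$ rounds with probability at least $(32k^3)^{-3r}$.

In that state the algorithm finishes with probability $\frac14$. It marks exactly the faulty paths with probability at least $(2k)^{-r}(1-\frac1{2k})^k\ge\frac12(2k)^{-r}$. It shortcuts each of them as in Lemma~\ref{lem:shortcut} with probability at least $1/(8k^2)$. Altogether it succeeds with probability at least
\[ \tfrac18\,(32k^3)^{-3r}(16k^3)^{-r}\ \ge\ \tfrac18\,(32k^3)^{-4r}. \]

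\subsection{Branching analysis}

We turn to Theorem~\ref{thm:star-det}. We try all sequences of at most $3r$ operations, each followed by all ways of shortcutting at most $r$ paths. Branches in which the flow exceeds $k$, or the final flow is not maximum, are dropped. The sets $J$ are taken from a family that contains a suitable isolating set. If these families have size at most $\sigma$, each operation or shortcut has $\Oh(k^2\sigma)$ possible arguments, and there are $(k\sigma)^{\Oh(r)}$ branches.

Lemma~\ref{lem:primes} with $M=n$ and $d=2k$ gives $\sigma=(k\log n)^{\Oh(1)}$. This proves part (a).

For part (b) no shortcuts are needed. In $s$-extensions we use the following lemma with $H=G+A$, and in $t$-extensions we use its mirror image. It gives $\sigma=k^{\Oh(1)}$ and so completes the proof.

\begin{lemma}\label{lem:selector}
Let $P$ be an $st$-path in a graph $H$, partitioned into consecutive nonempty intervals $I_1,\dots,I_h$. In time $2^{\Oh(k)}|H|^{\Oh(1)}$ one can compute a family $\mathcal J$ of $k^{\Oh(1)}$ subsets of $[h]$ with the following property. Let $S$ be any vertex set with $s\in S$ and $t\notin S$ such that $Z=\delta_H^+(S)$ is a minimal $st$-cut of size at most $k$. If $i\in[h]$ and $D(i)=\{j<i\mid I_j\not\subseteq S\}$ has at most $k$ elements, then some member of $\mathcal J$ isolates $i$ from $D(i)$.
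\end{lemma}
\begin{proof}
For each $i\in[h]$ we first compute a set $N_i\subseteq[i-1]$ of size $2^{\Oh(k)}$ that contains $D(i)$ for all $S$ as in the statement with $|D(i)|\le k$.

Build $H_i$ from $H$ by adding a vertex $x_0$ and, for each $j\in[i-1]$, a vertex $x_j$, a unit arc $(x_0,x_j)$, and infinite-capacity arcs from $x_j$ to all vertices of $I_j$. Apply Theorem~\ref{thm:imp} to $H_i$ with $x=x_0$, $y=t$, and $q=2k$. Let $N_i^0$ be the set of indices $j$ such that $x_j$ lies in a listed set. An admissible set contains at most $2k$ of the vertices $x_j$, so $|N_i^0|\le2k\cdot16^k$. Put
\[ N_i=\{j<i\mid 0\le j-j'<k\text{ for some }j'\in N_i^0\}, \qquad\text{so that}\qquad |N_i|\le2k^2\,16^k. \]

To see that $D(i)\subseteq N_i$, let $U$ be the set of vertices that reach $t$ in $H-Z$. Then $U\cap S=\emptyset$ and $\delta_H^-(U)\subseteq Z$. By the minimality of $Z$, the set $U$ contains the heads of all arcs of $Z$. Consider
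\[ U'=U\cup\{x_j\mid j\in[i-1],\ I_j\cap U\ne\emptyset\}. \]
Every vertex of $U'$ reaches $t$ inside $U'$. An arc of $H_i$ entering $U'$ belongs to $Z$ or is of the form $(x_0,x_j)$ with $j\in D(i)$. So $U'$ is admissible, and $N_i^0$ contains every $j<i$ for which $I_j$ meets $U$.

Let $j\in D(i)$ and $v\in I_j\setminus S$. Take the maximal subpath of $P$ that contains $v$ and avoids $S$. Its first vertex is the head of an arc of $Z$, so it lies in $U\cap I_{j'}$ for some $j'\le j$, and $j'\in N_i^0$. All of $j',\dots,j$ belong to $D(i)$, so $j-j'<k$. Thus $j\in N_i$.

Now let $M=2k^216^k+1$. Color the indices $1,\dots,h$ greedily in this order to get $\chi\colon[h]\to[M]$ with $\chi(i)\notin\chi(N_i)$ for all $i$. Let $\mathcal J$ consist of the preimages under $\chi$ of the sets given by Lemma~\ref{lem:primes} for $M$ and $d=k$. There are $(k\log M)^{\Oh(1)}=k^{\Oh(1)}$ of them. One of these sets isolates $\chi(i)$ from $\chi(D(i))$, and its preimage isolates $i$ from $D(i)$.
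\end{proof}

\subsection{A lower bound}

\begin{proposition}\label{prop:lb}
Let $\lambda,r\ge1$ and $k=\lambda+r$. There is a graph $G$ with maximum $st$-flow $\lambda$ and with $\binom{k-1}{r}$ minimal $st$-cuts of size $k$ such that, for every $A$, at most one of them is a minimum $st$-cut of $G+A$.
\end{proposition}
\begin{proof}
Take $\lambda$ internally disjoint $st$-paths with $r+1$ arcs each, and replace the $j$-th arc of every path by $j$ parallel unit arcs. For $a\in[r+1]^\lambda$, let $Z_a$ be the minimal cut that takes the $a_i$-th group of arcs on path $i$, and let $S_a$ be its $s$-side. Then $|Z_a|=\sum_ia_i$, and $\binom{k-1}{r}$ vectors have sum $k$.

Let $a\ne a'$ have sum $k$, and suppose that $Z_a$ and $Z_{a'}$ are both cuts of $G+A$. Every vertex outside $S_a$ reaches $t$ in $G-Z_a$, so no arc of $A$ leaves $S_a$. The same holds for $S_{a'}$, and hence for $S_a\cap S_{a'}=S_{\min(a,a')}$, with the minimum taken coordinatewise. So $Z_{\min(a,a')}$ is a cut of $G+A$ with fewer than $k$ arcs.
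\end{proof}

\section{Applications}\label{sec:app}

In this section, to \emph{guess} means to branch over all options. We follow the branch in which all guesses agree with a fixed solution. A branch is dropped if one of its steps is undefined, and every output is checked before it is accepted.

Both applications end with the same minimum cut computation, a variant of the last step of the bundled cut algorithm in~\cite{I}. A \emph{track} is a nonempty sequence $Q=(e_1,\dots,e_p)$ of distinct unit arcs. Let $A(Q)$ consist of the arcs that complete $Q$ to an $st$-walk: from $s$ to the tail of $e_1$, from the head of each $e_j$ to the tail of $e_{j+1}$, and from the head of $e_p$ to $t$.

Let $s\in S$ and $t\notin S$. We call $Q$ an \emph{$S$-track at $z$} if $z$ is an arc of $Q$ leaving $S$, all earlier arcs have both ends in $S$, and all later arcs have both ends outside $S$. In that case no arc of $A(Q)$ leaves $S$. If an $st$-path leaves $S$ only through $z$, then any subsequence of its unit arcs that contains $z$ is an $S$-track at $z$.

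\begin{lemma}\label{lem:sync}
Let $\tracks_1,\dots,\tracks_\kappa$ be nonempty groups of tracks in a graph $H$, where no two tracks share an arc and all tracks of $\tracks_c$ have length $n_c$. Let $\omega_c\colon[n_c]\to\mathbb Z_+$ be weights. Call $a\in\prod_c[n_c]$ \emph{feasible} if there is a set $S$ with $s\in S$ and $t\notin S$ such that each track of each $\tracks_c$ is an $S$-track at its $a_c$-th arc, and no other arc of $H$ leaves $S$. In polynomial time one can find a feasible vector minimizing $\sum_c\omega_c(a_c)$, if one exists.
\end{lemma}
\begin{proof}
Give infinite capacity to all arcs outside the tracks, and add $A(Q)$ for every track $Q$. For all $c$ and $j\in[n_c]$, join the tails of the $j$-th arcs of the tracks of $\tracks_c$ by infinite-capacity arcs in both directions.

Let $N$ be the number of tracks. Every cut of the new graph has at least $N$ arcs. If $\delta^+(S)$ is a cut with exactly $N$ arcs, the walk of each track leaves $S$ exactly once. So every track is an $S$-track, and the joined tails force the same position throughout a group. Conversely, a set $S$ witnessing feasibility defines a cut with $N$ arcs in the new graph.

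Let $\Omega$ exceed the sum of all weights. Give each track arc capacity $\Omega$, and add $\omega_c(j)$ to the capacity of the $j$-th arc of one track in each $\tracks_c$. If a feasible vector exists, a cut of minimum capacity yields an optimal one.
\end{proof}

\subsection{\textsc{Weighted Bundled Cut} with pairwise linked deletable edges}\label{ss:bundled}

The input consists of $G,s,t$, pairwise disjoint sets of arcs called \emph{bundles}, a positive integer weight for each bundle, and integers $k,W$. A solution is an $st$-cut contained in the union of at most $k$ bundles of total weight at most $W$. An arc is \emph{deletable} if it and all arcs parallel to it belong to bundles. The instance has \emph{pairwise linked deletable edges} if, for any two deletable arcs of a bundle $B$, some endpoint of one of them reaches some endpoint of the other using only arcs of $B$ and undeletable arcs.

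\begin{proof}[Proof of Theorem~\ref{thm:bundled}]
Fix a solution $Z$ that is a minimal cut, with $s$-side $S$. It has only deletable arcs, so $|Z|\le kd$. Using Theorem~\ref{thm:star-det}(b), guess a compatible pair $(A,\{P_1,\dots,P_\mu\})$, and let $z_i$ be the arc of $Z$ on $P_i$. Let $B_1,\dots,B_\kappa$ be the bundles that meet $Z$. Guess $\kappa$ and the sets $K_c=\{i\mid z_i\in B_c\}$.

By Theorem~\ref{thm:cc}, guess a coloring of the bundles in which $B_c$ has color $c$. Also guess a labeling of the deletable arcs in which $z_i$ has label $i$ and all other deletable arcs of $B_1,\dots,B_\kappa$ have label $0$. A bundle $B$ of color $c$ is a \emph{candidate} if for each $i\in K_c$ it has exactly one arc $e(B,i)$ with label $i$, and this arc lies on $P_i$. In particular, $B_c$ is a candidate.

For a candidate $B$ of color $c$, define a digraph $F_B$ on $K_c$. It has an arc $(i,j)$ if an endpoint of $e(B,i)$ reaches an endpoint of $e(B,j)$ in $G$ using only arcs of $B$ and undeletable arcs. Any two vertices of $F_B$ are adjacent, so some vertex reaches all the others. Guess such a vertex $i_c$ for $F_{B_c}$. Discard the candidates $B$ of color $c$ for which $i_c$ does not reach all of $F_B$. (In~\cite{I} a direction is guessed for every pair of indices instead.)

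Suppose that $B,B'$ are remaining candidates of color $c$, that $e(B,i_c)$ precedes $e(B',i_c)$ on $P_{i_c}$, and that the order is opposite on some $P_i$ with $i\in K_c$. A path from $i_c$ to $i$ in $F_B$ contains an arc $(j,j')$ such that $e(B,j)$ precedes $e(B',j)$ and $e(B,j')$ follows $e(B',j')$. If $B'=B_c$, then $B\cap Z=\emptyset$, and this arc of $F_B$ gives a path in $G-Z$ from $S$ to its complement. That is impossible, so we discard $B'$.

When this rule no longer applies, the candidates of color $c$ appear in the same order on all paths $P_i$, $i\in K_c$. Their arcs $e(B,i)$ form a group $\tracks_c$ with one track for each $i\in K_c$. Apply Lemma~\ref{lem:sync} to $G$ with the bundle weights. The vector selecting $B_1,\dots,B_\kappa$ is feasible, and every feasible vector selects $\kappa$ bundles that contain an $st$-cut. The number of branches is $2^{\Oh(kd\log(kd))}|G|^{\Oh(1)}$.
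\end{proof}

\subsection{Weighted Directed Feedback Vertex Set}

Given terminal pairs $(s_i,t_i)_{i=1}^b$, a \emph{skew multicut} is a set of arcs that meets every path from $s_i$ to $t_j$ with $i\le j$. \textsc{Weighted Skew Multicut} asks for one with at most $k$ arcs and weight at most $W$.

Add new vertices $s$ and $t$. Let $G_i$ be $G$ together with infinite-capacity arcs $(s,s_j)$ for $j\le i$ and $(t_j,t)$ for $j\ge i$. A set of arcs of $G$ is a skew multicut exactly when it is an $st$-cut of every $G_i$.

\begin{lemma}\label{lem:nested}
Let $Z$ be an inclusion-wise minimal skew multicut. Then $Z=Z_1\cup\dots\cup Z_b$, where $Z_i$ is a minimal $st$-cut of $G_i$ with $s$-side $S_i$, and $S_1\subseteq\dots\subseteq S_b$.
\end{lemma}
\begin{proof}
Let $U_i$ be the set of vertices that reach $t$ in $G_i-Z$, and let $S_i$ be the set of vertices that $s$ reaches in $G_i-U_i$. The paths defining $U_{i+1}$ avoid $s$, so they exist in $G_i$, and $U_{i+1}\subseteq U_i$. The paths defining $S_i$ avoid $U_i\ni t$, so they exist in $G_{i+1}-U_{i+1}$, and $S_i\subseteq S_{i+1}$.

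Put $Z_i=\delta^+_{G_i}(S_i)$. Each arc of $Z_i$ enters $U_i$ and so belongs to $Z$. Its tail is reached from $s$ inside $S_i$, and its head reaches $t$ inside $U_i$. Hence $Z_i$ is a minimal cut with $s$-side $S_i$. The union of the sets $Z_i$ is a skew multicut, so it equals $Z$.
\end{proof}

The cuts $Z_i$ may have total size $kb$, so augmenting each of them separately is expensive. We instead reuse tracks between different indices. For tracks $Q,Q'$, let $Q\wedge Q'$ be the subsequence of $Q$ formed by those arcs $e$, common to both tracks, for which no arc comes before $e$ in $Q$ and after $e$ in $Q'$.

\begin{lemma}\label{lem:merge}
Let $S\subseteq S'$, let $Q$ be an $S$-track at $z$, and let $Q'$ be an $S'$-track at $z$. Then $Q\wedge Q'$ is an $S''$-track at $z$ whenever $S\subseteq S''\subseteq S'$.
\end{lemma}
\begin{proof}
Arcs before $z$ in $Q$ lie inside $S$, and arcs after $z$ in $Q'$ lie outside $S'$. No arc does both, so $z$ belongs to $Q\wedge Q'$. By construction, the arcs of $Q\wedge Q'$ have the same order in $Q$ and in $Q'$. So those before $z$ lie inside $S$ and those after $z$ lie outside $S'$. Finally, $z$ goes from $S$ to the complement of $S'$.
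\end{proof}

\begin{theorem}\label{thm:skew}
\textsc{Weighted Skew Multicut} can be solved in time $2^{\Oh(k\log k\log(b+1))}(b+|G|)^{\Oh(1)}$.
\end{theorem}
\begin{proof}
Fix an inclusion-wise minimal solution $Z=\{z_1,\dots,z_\kappa\}$. Take $Z_i,S_i$ from Lemma~\ref{lem:nested} and put $Z_0=Z_{b+1}=\emptyset$. As the sets $S_i$ are nested, $\{i\mid z_c\in Z_i\}$ is a nonempty interval $[p_c,q_c]$. Guess $\kappa$ and these intervals. By Theorem~\ref{thm:cc}, guess a coloring of the arcs of $G$ in which $z_c$ has color $c$.

For every $c$ and every $i\in[p_c,q_c]$ we construct an $S_i$-track $Q_{i,c}$ at $z_c$ whose arcs have color $c$. We use a recursive procedure on pairs $(l,h)$, starting with $(0,b+1)$. When it is called, the tracks for the indices $l$ and $h$ are available. If $h=l+1$, it does nothing. Otherwise let $i=\lfloor(l+h)/2\rfloor$. Call a color $c$ \emph{old} if $z_c\in Z_l\cap Z_h$, and \emph{new} if $z_c\in Z_i$ and $c$ is not old. The guessed intervals determine both sets of colors. Let $r_i$ be the number of new colors.
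\begin{enumerate}
\item For old $c$, put $Q_{i,c}=Q_{l,c}\wedge Q_{h,c}$. By Lemma~\ref{lem:merge} this is an $S_i$-track at $z_c$.
\item Add $A(Q_{i,c})$ to $G_i$ for all old $c$, obtaining $G_i'$. No added arc leaves $S_i$, so $Z_i$ is a minimal cut of $G_i'$ with $s$-side $S_i$. Tracks of different colors share no arc, so they give a flow of value $|Z_i|-r_i$. Hence $Z_i$ has excess at most $r_i$ in $G_i'$.
\item Apply Theorem~\ref{thm:star-det}(b) to $G_i'$ and $r_i$, and guess a pair compatible with $Z_i$. For each new $c$, guess the flow path containing $z_c$, and let $Q_{i,c}$ be the sequence of its arcs of color $c$. This step has $k^{\Oh(r_i)}$ options.
\item Call the procedure on $(l,i)$ and on $(i,h)$.
\end{enumerate}

If $c$ is new in the call $(l,h)$, then $p_c$ or $q_c$ lies strictly between $l$ and $h$. The open intervals of the calls at one depth are disjoint, so $c$ is new in at most two of them. Therefore
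\[ \sum_{i=1}^b r_i\le 2k\lceil\log_2(b+1)\rceil, \]
and the whole procedure creates $k^{\Oh(k\log(b+1))}$ branches.

Finally, put $Q_c=Q_{p_c,c}\wedge Q_{q_c,c}$. By Lemma~\ref{lem:merge} it is an $S_i$-track at $z_c$ for all $i\in[p_c,q_c]$. Let $H$ be the union of copies of $G_1,\dots,G_b$ that share only $s$ and $t$. Let $\tracks_c$ consist of the copies of $Q_c$ in the graphs $G_i$ with $i\in[p_c,q_c]$, and let $\omega_c(j)$ be the weight of the $j$-th arc of $Q_c$.

The vector selecting $z_1,\dots,z_\kappa$ is feasible, as witnessed by the union of the copies of the sets $S_i$. Conversely, any feasible vector selects $\kappa$ arcs of $G$ that contain an $st$-cut of every $G_i$. Thus Lemma~\ref{lem:sync} finds a skew multicut with $\kappa$ arcs and weight at most that of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dfvs}]
The vertex version reduces to the arc version: split every vertex into an arc carrying its weight, and give the original arcs weight $W+1$. For the arc version we use the reduction of Chen et al.~\cite{CLLOR}. Their algorithm finds, in time $4^kk!\,|G|^{\Oh(1)}$, a set $F$ of at most $k$ vertices hitting all cycles, if one exists. If none exists, there is no solution.

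Try all orderings $v_1,\dots,v_b$ of $F$. Split each $v_i$ into a vertex $s_i$ with its outgoing arcs and a vertex $t_i$ with its incoming arcs. Every cycle of $G$ gives a path from some $s_i$ to some $t_j$ with $i\le j$, so every skew multicut is a feedback arc set. Conversely, a feedback arc set $Z$ is a skew multicut when $F$ is listed in a reverse topological order of $G-Z$. It remains to apply Theorem~\ref{thm:skew} at most $k!$ times with $b\le k$.
\end{proof}

\end{document}
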